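\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\dA}{\,\mathrm{d}A}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[The ground state conjecture for quantum layers]{On the ground state conjecture for curved quantum layers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Dirichlet Laplacian on a layer of width $2a$ about a complete non-compact surface in $\R^3$ has spectrum below $(\pi/2a)^2$ unless the surface is a plane. For asymptotically planar surfaces this yields a bound state. It settles a conjecture going back to Duclos, Exner and Krej\v{c}i\v{r}\'ik, in which the case of positive total Gauss curvature had remained. The surface only has to be of class $C^2$, and we assume no integrability, sign or symmetry of its curvature. We also show that there are infinitely many bound states unless the total curvature is one of the numbers $0,-4\pi,-8\pi,\ldots$ Analogous results hold for tubes about surfaces of any codimension. The proof applies a quantitative Liouville comparison principle twice, with a smoothing of the surface in between.
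\end{abstract}

\maketitle

\section{Introduction}
Let $\Sigma$ be a complete non-compact surface in $\R^3$ with unit normal $N$, and let
\[
\Omega=\{x+tN(x)\mid x\in\Sigma,\ |t|<a\},
\]
where $a$ is less than the infimum of the radii of curvature of $\Sigma$. The Dirichlet Laplacian on $\Omega$ describes a quantum particle confined to this layer. If $\Sigma$ is a plane, then its spectrum is $[\kappa^2,\infty)$ with
\[
\kappa=\frac{\pi}{2a}.
\]
If $\Sigma$ is \emph{asymptotically planar}, i.e., its principal curvatures tend to zero at infinity, then there is still no essential spectrum below $\kappa^2$. The \emph{ground state conjecture} asserts that there is an eigenvalue below $\kappa^2$ whenever $\Sigma$ is asymptotically planar, has integrable Gauss curvature $K$, and is not a plane. The question originates in the work of Duclos, Exner and Krej\v{c}i\v{r}\'ik \cite{DEK} from 2001, see also \cite{CEK,LR} and the monograph \cite{EK}. Its counterpart for strips and tubes about curves is classical \cite{ES,GJ,DE}.

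The known results depend on the sign of the total curvature $\int_\Sigma K$. For $\int_\Sigma K\le0$, the conjecture was proved in \cite{DEK} for surfaces with a pole, and in general by Carron, Exner and Krej\v{c}i\v{r}\'ik \cite{CEK}. For $\int_\Sigma K>0$, these papers need one of three further hypotheses: the layer is thin, or the surface has a rotationally symmetric end, or the mean curvature is not in $L^2$ while its gradient is. Lin and Lu treated convex graphs \cite{LL07} and surfaces which are ruled outside a compact set \cite{LL07b}, and they extended the case $\int_\Sigma K\le 0$ to higher codimension \cite{LL06}. The strongest results known to us are those of Lu and Rowlett \cite{LR}. They cover surfaces with $K\ge0$, a class which they call weakly $\kappa$-parabolic, and sufficiently thin layers about parabolic surfaces. Infinitely many eigenvalues have been found for special shapes, such as conical layers \cite{ET,DOR,OP} and layers about generalized paraboloids \cite{EL}.

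Here we prove the conjecture in full. In fact, Theorem~\ref{t:main} shows that
\begin{equation}\label{e:intro}
\inf\sigma(-\Delta_\Omega)<\kappa^2\qquad\mbox{unless $\Sigma$ is a plane},
\end{equation}
and this requires neither integrability of $K$ nor decay of the curvature. The same theorem contains a quantization result. If the spectrum below $\kappa^2$ consists of finitely many eigenvalues, counted with multiplicity, then the total curvature exists in a regularized sense and
\[
\int_\Sigma K\in\{0,-4\pi,-8\pi,\ldots\}.
\]
Each of these values occurs. So in the remaining case $\int_\Sigma K>0$ of the conjecture there are always \emph{infinitely many} bound states, see Theorem~\ref{t:conj}.

Let us describe the strategy. It resembles the way Das, Keller and Pinchover \cite{DKP} use the \emph{Liouville comparison principle} of Pinchover \cite{P} in their work on Landis' conjecture on graphs. There, a null-sequence of a critical comparison operator is multiplied by a subsolution $u$ of a positive operator $\cH$. A comparison of the two energy forms shows that the product is a null-sequence for $\cH$, and this forces $u$ to be an exact solution, namely the Agmon ground state. We assume that $\cH=-\Delta_\Omega-\kappa^2$ is positive and let the transversal mode $\chi=a^{-1/2}\cos\kappa t$ play the role of $u$. It is an exact solution only if $\Sigma$ is a plane. The comparison operator is
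\[
\cH'=-\tfrac52\Delta_\Sigma+K\qquad\mbox{on }\Sigma .
\]

The principle does not apply as it stands, since $\chi$ is not a subsolution and $\cH'$ is not known to be critical. We therefore use a version, Theorem~\ref{t:comparison}, which allows a sequence of \emph{bounded} energy in place of a null-sequence and bounds $\cH\chi$ in a dual norm. A first application shows that the mean curvature of $\Sigma$ lies in $W^{-1,2}$. The heat semigroup then turns $\Sigma$ into a surface with square integrable mean curvature and the same total curvature. This step replaces the assumptions on the gradient of the mean curvature in earlier work. By a theorem of White \cite{W}, the total curvature of the new surface is a multiple of $4\pi$. As it is at most $2\pi$, it is not positive. Hence $\cH'$ has a null-sequence after all, and a second application of the comparison theorem gives \eqref{e:intro}.

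Two ingredients are borrowed. Trial functions of the form $(\varphi+tf)\chi$ and the identities in Lemma~\ref{l:forms}(b) come from \cite{DEK,CEK}, which build on \cite{GJ}. The area estimate in Lemma~\ref{l:pog} follows the method of Pogorelov \cite{Pog}, as developed in \cite{CM,Cas,BC}.

Section~\ref{s:setup} fixes the notation and contains the comparison theorem. The main result is proved in Section~\ref{s:general}. We specialize it to asymptotically planar layers and to cones in Section~\ref{s:examples}, and extend it to higher codimension in Section~\ref{s:tubes}. The smoothing of the surface is carried out in the appendix.

\section{Set up and a quantitative comparison theorem}\label{s:setup}
This section introduces the two operators which we compare. The following conventions are used throughout.

\begin{itemize}
\item A \emph{surface} in $\R^n$ is a $C^2$-immersion $X:\Sigma\to\R^n$ of a connected, oriented, non-compact two-dimensional manifold without boundary, such that the induced metric $g$ is complete and the second fundamental form $\II$ is bounded.

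\item We write $\Delta=\operatorname{div}\nabla$ for the Laplacian of $g$, $K$ for the Gauss curvature, and $\bH=\tr\II=\Delta X$ for the mean curvature vector. Thus,
\begin{equation}\label{e:gauss}
|\II|^2=|\bH|^2-2K\qquad\mbox{and}\qquad K\le\tfrac14|\bH|^2 .
\end{equation}

\item Integrals over $\Sigma$ are taken with respect to the area measure $\mathrm{d}A$ of $g$ unless another measure is displayed. The norms of $L^2(\Sigma)$ and $W^{1,2}(\Sigma)$ are $\|\cdot\|_2$ and $\|\cdot\|_{1,2}$.

\item For open $U\subseteq\Sigma$, the space of Lipschitz functions with compact support in $U$ is $\Lip_c(U)$.

\item We write $\bH\in W^{-1,2}$ if there is a constant $C$ such that
\begin{equation}\label{e:dual}
\Big|\int_\Sigma\langle\bH,Z\rangle\Big|\le C\|Z\|_{1,2}\qquad\mbox{for all }Z\in\Lip_c(\Sigma)^n .
\end{equation}

\item A \emph{cut-off sequence} is a sequence $(\psi_j)$ in $\Lip_c(\Sigma)$ with $0\le\psi_j\le1$ and $\|\nabla\psi_j\|_2\to0$, such that $\psi_j=1$ on any given compact set for large $j$. The surface is \emph{parabolic}, i.e., $-\Delta$ is critical, if it admits a cut-off sequence.

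\item Constants $C$ may depend on the surface and on $a$, and may change from line to line.
\end{itemize}

Some of the results we quote concern smooth surfaces. We pass to these by Whitney's approximation theorem \cite[Chapter~2]{Hir}: for every continuous $\varepsilon:\Sigma\to(0,\infty)$ there is a smooth map $X_1:\Sigma\to\R^n$ with
\begin{equation}\label{e:whitney}
|\nabla(X_1-X)|+|\nabla^2(X_1-X)|\le\varepsilon\qquad\mbox{pointwise on }\Sigma .
\end{equation}

Now let $X$ be a surface in $\R^3$ with unit normal $N$. Let $S=\mathrm{d}N$ be its shape operator, with eigenvalues $k_1,k_2$, and set $h=k_1+k_2$, so that $\bH=-hN$. We fix $a>0$ with
\[
a\sup_\Sigma\|S\|<1 .
\]
The \emph{layer} about $\Sigma$ is $\Omega=\Sigma\times(-a,a)$, with the metric pulled back by the local diffeomorphism $(x,t)\mapsto X(x)+tN(x)$. If this map is injective, then $\Omega$ is the Euclidean domain from the introduction, but we do not need injectivity. The volume element of $\Omega$ is $J\dd t\dA$, where
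\[
J=(1+tk_1)(1+tk_2)=1+th+t^2K .
\]

For open $U\subseteq\Sigma$, let $\cD(U)$ be the space of Lipschitz functions with compact support in $U\times[-a,a]$ which vanish for $t=\pm a$. Let $\kappa=\pi/(2a)$. The space $\cD(\Sigma)$ is a form core for the shifted Dirichlet Laplacian $\cH=-\Delta_\Omega-\kappa^2$, whose energy form is
\[
\cQ(u,v)=\int_\Sigma\int_{-a}^a\Big(\big\langle(1+tS)^{-2}\nabla u,\nabla v\big\rangle+\partial_tu\,\partial_tv-\kappa^2uv\Big)J\dd t\dA .
\]
Here $\nabla$ acts in the variable $x$. The formula makes sense as soon as $v\in\cD(\Sigma)$ and $u$ is locally Lipschitz. We set $\cQ(v)=\cQ(v,v)$ and call $\cH$ \emph{positive over $U$} if $\cQ\ge0$ on $\cD(U)$.

Let $\cN\in\N_0\cup\{\infty\}$ be the dimension of the spectral subspace of $-\Delta_\Omega$ for the interval $(-\infty,\kappa^2)$. By the min-max principle, it is the supremum of the dimensions of the subspaces of $\cD(\Sigma)$ on which $\cQ$ is negative definite. So $\cN=0$ means that $\cH$ is positive over $\Sigma$. If $\cN<\infty$, then $\cH$ is positive over the complement of a compact set. Otherwise we could successively choose infinitely many functions of negative energy with disjoint supports.

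The transversal ground state and the energy form of the comparison operator $\cH'$ are
\[
\chi(t)=a^{-1/2}\cos\kappa t\qquad\mbox{and}\qquad\cQ'(\varphi)=\int_\Sigma\big(\tfrac52|\nabla\varphi|^2+K\varphi^2\big).
\]
For $Z\in\Lip_c(\Sigma)^3$ we let $v_Z=\langle Z,tN\rangle\chi\in\cD(\Sigma)$.

\begin{lemma}\label{l:forms}
For all $\varphi\in\Lip_c(\Sigma)$ and $Z\in\Lip_c(\Sigma)^3$,
\begin{itemize}
\item[(a)] $\cQ(\varphi\chi)\le\cQ'(\varphi)$,
\item[(b)] $\cQ(\chi,\varphi\chi)=\int_\Sigma K\varphi$ \ and \ $\cQ(\chi,v_Z)=-\frac12\int_\Sigma\langle\bH,Z\rangle$,
\item[(c)] $\cQ(v_Z)\le C\|Z\|_{1,2}^2$.
\end{itemize}
\end{lemma}

\begin{proof}
As $\chi''=-\kappa^2\chi$, an integration by parts in $t$ gives
\[
\cQ(\chi,v)=-\int_\Sigma\int_{-a}^av\,\chi'\,(h+2tK)\dd t\dA,\qquad v\in\cD(\Sigma).
\]
We have $\int\chi\chi'\dd t=\int t^2\chi\chi'\dd t=0$ by parity, and $\int t\chi\chi'\dd t=-\frac12\int\chi^2\dd t=-\frac12$. This proves (b).

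For (a), the definition of $\cQ$ and (b) yield
\[
\cQ(\varphi\chi)=\int_\Sigma\langle B\nabla\varphi,\nabla\varphi\rangle+\cQ(\chi,\varphi^2\chi)=\int_\Sigma\big(\langle B\nabla\varphi,\nabla\varphi\rangle+K\varphi^2\big),
\]
where $B=\int_{-a}^a\chi^2J\,(1+tS)^{-2}\dd t$. Averaging over $\pm t$, we see that the eigenvalue of $B$ in the first principal direction is
\[
\int_{-a}^a\chi^2\,\frac{1+tk_2}{1+tk_1}\dd t=\int_{-a}^a\chi^2\,\frac{1-t^2k_1k_2}{1-t^2k_1^2}\dd t\le\int_{-1}^1\cos^2\Big(\frac{\pi\tau}2\Big)\Big(\frac{2}{1-\tau^2}-1\Big)\dd\tau .
\]
Since $0\le\cos(\pi\tau/2)\le1-\tau^2$ on $[-1,1]$, the right hand side is at most $8/\pi-1<5/2$. The other eigenvalue obeys the same bound.

Finally, (c) holds because $J$, $(1+tS)^{-1}$ and $\nabla N$ are bounded.
\end{proof}

The next theorem is our form of the Liouville comparison principle, cf.\ \cite[Theorem~2.1]{DKP} and \cite{P}. Lemma~\ref{l:forms}(a) takes the place of the comparison of edge weights in \cite{DKP}, and the number $E$ measures how far the given sequence is from being a null-sequence.

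\begin{thm}[Quantitative Liouville comparison]\label{t:comparison}
Let $U'\subseteq U\subseteq\Sigma$ be open and let $(\varphi_j)$ be a sequence in $\Lip_c(U)$. Assume that
\begin{itemize}
\item[(a)] $\cH$ is positive over $U$,
\item[(b)] $\varphi_j\to1$ in $W^{1,2}_{\mathrm{loc}}(U')$,
\item[(c)] $E:=\liminf_{j\to\infty}\cQ'(\varphi_j)<\infty$.
\end{itemize}
Then $E\ge0$ and
\begin{equation}\label{e:Hbound}
\Big|\int_\Sigma\langle\bH,Z\rangle\Big|\le C\sqrt E\,\|Z\|_{1,2}\qquad\mbox{for all }Z\in\Lip_c(U')^3 .
\end{equation}
If $E=0$, then $\cH\chi=0$ weakly in $U'\times(-a,a)$, and $\II=0$ on $U'$.
\end{thm}

\begin{proof}
By (a) and Lemma~\ref{l:forms}(a), we have $0\le\cQ(\varphi_j\chi)\le\cQ'(\varphi_j)$, so $E\ge0$. Let $v\in\cD(U')$. The Cauchy--Schwarz inequality for the nonnegative form $\cQ$ on $\cD(U)$ gives
\[
\cQ(\varphi_j\chi,v)^2\le\cQ(\varphi_j\chi)\cQ(v)\le\cQ'(\varphi_j)\cQ(v).
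\]
By (b), the left hand side tends to $\cQ(\chi,v)^2$. Therefore,
\[
\cQ(\chi,v)^2\le E\,\cQ(v),\qquad v\in\cD(U').
\]
With $v=v_Z$, Lemma~\ref{l:forms}(b) and (c) give \eqref{e:Hbound}. If $E=0$, then $\cQ(\chi,\cdot)$ vanishes on $\cD(U')$. Hence $K=0$ and $\bH=0$ on $U'$ by Lemma~\ref{l:forms}(b), and $\II=0$ there by \eqref{e:gauss}.
\end{proof}

\section{General binding theorem}\label{s:general}
We come to the main result. It holds for every layer as defined in Section~\ref{s:setup}.

\begin{thm}\label{t:main}
Let $\Omega$ be the layer about a surface $\Sigma$ in $\R^3$.
\begin{itemize}
\item[(a)] If $\cN<\infty$, then $\Sigma$ is parabolic and of finite topological type, $\bH\in W^{-1,2}$, and there is $m\in\N_0$ such that
\[
\lim_{j\to\infty}\int_\Sigma K\psi_j^2=-4\pi m\qquad\mbox{for every cut-off sequence }(\psi_j).
\]
\item[(b)] We have $\cN=0$ if and only if $\Sigma$ is a plane.
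\end{itemize}
\end{thm}

The proof rests on two lemmas which do not involve the layer. With a view to Section~\ref{s:tubes}, we state them in $\R^n$. We say that $\cH'$ is \emph{positive near infinity} if $\cQ'\ge0$ on $\Lip_c(\Sigma\setminus\Sigma_0)$ for some compact set $\Sigma_0$. In this case, $\eta:\Sigma\to[0,1]$ denotes a fixed Lipschitz function which vanishes in a neighborhood of $\Sigma_0$ and equals $1$ outside a larger compact set $\Sigma_1$.

The first lemma provides a sequence of bounded energy. We need the inequality of Fiala, Hartman and Shiohama--Tanaka, see \cite{ST} and the accounts in \cite{Cas,BC}. On a smooth complete non-compact surface, let $B_r$ be the geodesic balls about a fixed point and let $\ell(r)$ be the length of $\partial B_r$. As these balls have Euler characteristic at most $1$, the inequality gives
\begin{equation}\label{e:fiala}
\ell(r)\le2\pi r-\int_0^r\Big(\int_{B_s}K\Big)\dd s\qquad\mbox{for almost every }r>0 .
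\end{equation}

\begin{lemma}\label{l:pog}
Let $\Sigma$ be a surface in $\R^n$ such that $\cH'$ is positive near infinity. Then $\Sigma$ is parabolic, and there are $\varphi_j\in\Lip_c(\Sigma\setminus\Sigma_0)$ with $\varphi_j\to1$ in $W^{1,2}_{\mathrm{loc}}(\Sigma\setminus\Sigma_1)$ and $\sup_j\cQ'(\varphi_j)<\infty$.
\end{lemma}

\begin{proof}
By \eqref{e:whitney}, there is a smooth immersion $X_1$ whose metric $g_1$ is comparable to $g$ and satisfies
\[
\int_\Sigma|K\dA-K_1\dA_1|\le1,\qquad\int_\Sigma|\nabla\varphi|^2\dA\le\frac{11}{10}\int_\Sigma|\nabla\varphi|_{1}^2\dA_1\quad\mbox{for }\varphi\in\Lip_c(\Sigma).
\]
In this proof, distances, balls and $\ell$ refer to $g_1$. Let $\rho$ be the distance to a fixed point. For $R\ge1$, set $\zeta_R=(1-\rho/R)_+^2$ and $f(r)=(1-r/R)^4$. Taylor's formula gives $f(\rho)=\int_\rho^R(r-\rho)f''(r)\dd r$ on $B_R$. As $f''\ge0$, Fubini's theorem and \eqref{e:fiala} yield
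\begin{align*}
\int_\Sigma K_1\zeta_R^2\dA_1&=\int_0^Rf''(r)\int_0^r\Big(\int_{B_s}K_1\dA_1\Big)\dd s\dd r\\
&\le\int_0^Rf''(r)\big(2\pi r-\ell(r)\big)\dd r=2\pi-\frac{12}{R^2}\int_\Sigma\zeta_R\dA_1 .
\end{align*}
Moreover, $|\nabla\zeta_R|_1^2=4\zeta_R/R^2$ almost everywhere, and $\frac52\cdot\frac{11}{10}\cdot4=11$. Thus,
\[
\cQ'(\zeta_R)\le2\pi+1-\frac1{R^2}\int_\Sigma\zeta_R\dA_1\le2\pi+1-\frac{A_1(B_{R/2})}{4R^2}.
\]
The functions $\zeta_R$ and $\eta\zeta_R$ agree outside $\Sigma_1$, and they are bounded and Lipschitz uniformly in $R$. Hence,
\[
0\le\cQ'(\eta\zeta_R)\le\cQ'(\zeta_R)+C\le C-\frac{A_1(B_{R/2})}{4R^2}.
\]
So $\varphi_j=\eta\zeta_j$ has the required properties. Furthermore, $A_1(B_R)\le CR^2$ for $R\ge1$. Consequently, the functions $\psi_j=\min\{1,(2-\log\rho/\log j)_+\}$, $j\ge2$, satisfy $\|\nabla\psi_j\|_2^2\le C/\log j$ and form a cut-off sequence.
\end{proof}

For the second lemma, we recall three facts about a smooth, complete, connected, oriented, non-compact immersed surface in $\R^n$ with $\int_\Sigma|\II|^2<\infty$.
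\begin{itemize}
\item It has finite genus $\gamma$ and finitely many ends, say $e\ge1$ (Huber \cite{Hub}).
\item Its ends have integer multiplicities $d_1,\ldots,d_e\ge1$, and its total curvature equals $2\pi(2-2\gamma-e-\sum_id_i)$ (M\"uller and \v{S}ver\'ak \cite[Section~4.2]{MS}). In particular, the total curvature lies in $-2\pi\N_0$.
\item If $n=3$, then the total curvature is an integer multiple of $4\pi$ (White \cite{W}).
\end{itemize}
For $n=3$, the second fact may be replaced by the Cohn-Vossen inequality $\int_\Sigma K\le2\pi$.

\begin{lemma}\label{l:quant}
Let $\Sigma$ be a surface in $\R^n$ such that $\cH'$ is positive near infinity and $\bH\in W^{-1,2}$. Then $\Sigma$ has finite topological type, and there is $l\in\N_0$ such that $\int_\Sigma K\psi_j^2\to-2\pi l$ for every cut-off sequence $(\psi_j)$. If $n=3$, then $l$ is even.
\end{lemma}

\begin{proof}
Let $\bar X$ be the smooth immersion given by Lemma~\ref{l:smooth}. Its metric is comparable to $g$, hence complete, and $\bar\bH\in L^2$. Let $(\psi_j)$ be any cut-off sequence; there is one by Lemma~\ref{l:pog}. Lemma~\ref{l:smooth} also gives
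\begin{equation}\label{e:same}
\int_\Sigma K\psi_j^2\dA-\int_\Sigma\bar K\psi_j^2\dd\bar A\to0 .
\end{equation}
For large $j$, we have $\psi_j=1$ near $\Sigma_1$, so that $\cQ'(\psi_j)-\cQ'(\eta\psi_j)$ does not depend on $j$. Since $\cQ'(\eta\psi_j)\ge0$ and $\|\nabla\psi_j\|_2\to0$, the first integral in \eqref{e:same} is bounded from below. Hence, so is the second.

By \eqref{e:gauss}, $\bar K_+\le|\bar\bH|^2/4$ is integrable. Thus $\int_\Sigma\bar K_-\psi_j^2\dd\bar A$ is bounded, and $\bar K_-$ is integrable by Fatou's lemma. Using \eqref{e:gauss} again, we see that the second fundamental form of $\bar X$ is square integrable. The facts recalled above show that $\Sigma$ has finite topological type and $\int_\Sigma\bar K\dd\bar A=-2\pi l$ with $l\in\N_0$, where $l$ is even if $n=3$. Now \eqref{e:same} and dominated convergence finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
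(a) As $\cN<\infty$, the operator $\cH$ is positive over $U=\Sigma\setminus\Sigma_0$ for a compact set $\Sigma_0$. By Lemma~\ref{l:forms}(a), $\cQ'\ge0$ on $\Lip_c(U)$. Lemma~\ref{l:pog} shows that $\Sigma$ is parabolic. It also provides a sequence $(\varphi_j)$ to which Theorem~\ref{t:comparison} applies with $U'=\Sigma\setminus\Sigma_1$. So \eqref{e:dual} holds for all $Z$ supported in $U'$.

Fix $\theta\in\Lip_c(\Sigma)$ which equals $1$ near $\Sigma_1$, and write a general $Z$ as $\theta Z+(1-\theta)Z$. The second summand is supported in $U'$, and the first contributes at most $\|\theta\bH\|_2\|Z\|_2$. Hence $\bH\in W^{-1,2}$. The remaining claims follow from Lemma~\ref{l:quant}.

(b) For a plane, $\cN=0$ by separation of variables. Conversely, let $\cN=0$. By (a), there is a cut-off sequence $(\psi_j)$, and
\[
\cQ'(\psi_j)=\tfrac52\|\nabla\psi_j\|_2^2+\int_\Sigma K\psi_j^2\to-4\pi m\le0 .
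\]
We apply Theorem~\ref{t:comparison} a second time, now with $U=U'=\Sigma$ and $\varphi_j=\psi_j$. It gives $E=-4\pi m\ge0$. Thus $E=0$, and therefore $\II=0$ on $\Sigma$. Being complete and connected, $\Sigma$ is a plane.
\end{proof}

\begin{rem}
Theorem~\ref{t:main} is sharp in two respects.

First, every $m\in\N_0$ occurs. Take a smooth embedded surface of genus $m$ which coincides with a plane outside a ball, and let $a$ be small. Its total curvature is $-4\pi m$ by the Gauss--Bonnet theorem. A Neumann condition on a large cylinder splits the layer into a bounded Lipschitz domain and a flat part whose spectrum lies in $[\kappa^2,\infty)$. Hence $\cN<\infty$.

Secondly, (b) fails for compact surfaces. On the spherical shell $\{R<|y|<R+2a\}$, the function $|y|^{-1}\sin\kappa(|y|-R)$ is a positive Dirichlet eigenfunction with eigenvalue $\kappa^2$.
\end{rem}

\begin{cor}\label{c:infinite}
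We have $\cN=\infty$ in each of the following cases:
\begin{itemize}
\item[(a)] $K$ is integrable and $\int_\Sigma K\notin-4\pi\N_0$,
\item[(b)] exactly one of the functions $K_+$ and $K_-$ is integrable,
\item[(c)] $\Sigma$ is not parabolic, or has infinite genus, or has infinitely many ends.
\end{itemize}
\end{cor}

\begin{proof}
Along any cut-off sequence, $\int_\Sigma K\psi_j^2$ tends to $\int_\Sigma K$ in case (a) and to $\pm\infty$ in case (b). So each of the three cases is incompatible with the conclusion of Theorem~\ref{t:main}(a).
\end{proof}

\section{Asymptotically planar layers and cones}\label{s:examples}
For a general surface, the spectrum below $\kappa^2$ may be essential, as it is for a circular cylinder. We now turn to surfaces for which it consists of eigenvalues.

\subsection{Asymptotically planar layers}
Part (a) of the following theorem contains the ground state conjecture.

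\begin{thm}\label{t:conj}
Let $\Sigma$ be an asymptotically planar surface in $\R^3$ which is not a plane, and let $a\sup_\Sigma\|S\|<1$.
\begin{itemize}
\item[(a)] The bottom of the spectrum of $-\Delta_\Omega$ is an isolated eigenvalue, and it is less than $\kappa^2$.
\item[(b)] If $K$ is integrable and $\int_\Sigma K\notin-4\pi\N_0$, in particular if $\int_\Sigma K>0$, then $-\Delta_\Omega$ has infinitely many eigenvalues below $\kappa^2$.
\end{itemize}
\end{thm}

\begin{proof}
We recall why there is no essential spectrum below $\kappa^2$, cf.\ \cite{DEK,CEK}. Given $\varepsilon\in(0,1)$, we have $|J-1|\le\varepsilon$ over the complement $U$ of a compact set. For $u\in\cD(U)$, the Poincar\'e inequality on $(-a,a)$ gives
\[
\int_\Sigma\int_{-a}^a(\partial_tu)^2J\dd t\dA\ge\frac{1-\varepsilon}{1+\varepsilon}\,\kappa^2\int_\Sigma\int_{-a}^au^2J\dd t\dA .
\]
By the decomposition principle, the essential spectrum does not change when the part of the layer over a compact subset of $\Sigma$ is removed. So it is contained in $[\kappa^2,\infty)$, and $\cN$ counts isolated eigenvalues of finite multiplicity. Now (a) follows from Theorem~\ref{t:main}(b), and (b) from Corollary~\ref{c:infinite}.
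\end{proof}

\begin{rem}
Suppose that $K\ge0$ and $K\not\equiv0$. Then $0<\int_\Sigma K\le2\pi$ by the Cohn-Vossen inequality. In this case \cite{LR} provides one eigenvalue, while Theorem~\ref{t:conj}(b) provides infinitely many.
\end{rem}

\subsection{Cones}
The condition $\bH\in W^{-1,2}$ also detects surfaces whose total curvature happens to lie in $-4\pi\N_0$. For asymptotically planar surfaces, the next result gives infinitely many eigenvalues. Layers about entire cones were studied in \cite{ET,DOR,OP}, and the last two papers also determine the eigenvalue asymptotics. Here a single sector suffices, and the rest of the surface is arbitrary.

\begin{thm}\label{t:cone}
Let $\omega:I\to\mathbb S^2$ be a smooth unit speed curve on an open interval which is not an arc of a great circle. If an open subset of the surface $\Sigma$ is parametrized by $X(r,s)=r\omega(s)$ with $r>r_0$ and $s\in I$, then $\cN=\infty$.
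\end{thm}

\begin{proof}
On this subset $\mathrm{d}A=r\dd r\dd s$ and $h=k(s)/r$, where $\pm k$ is the geodesic curvature of $\omega$. As $k\not\equiv0$, we can choose $f\in C_c^\infty((1,2)\times I)$ with $\iint kf\dd r\dd s=1$. For large $j$, the fields $Z_j=2^{-j}f(2^{-j}r,s)N$ have disjoint supports and satisfy
\[
\|Z_j\|_{1,2}\le C\qquad\mbox{and}\qquad\int_\Sigma\langle\bH,Z_j\rangle=-1 .
\]
The sum of $M$ of them has norm at most $C\sqrt M$, and its pairing with $\bH$ is $-M$. Hence $\bH\notin W^{-1,2}$, and Theorem~\ref{t:main}(a) gives $\cN=\infty$.
\end{proof}

\section{On tubes in higher codimension}\label{s:tubes}
Let $X$ be a surface in $\R^n$ with $n=2+k$ and $k\ge2$. For a normal vector $\xi$, define $S_\xi$ by $\langle S_\xi\,\cdot,\cdot\rangle=-\langle\II,\xi\rangle$, and assume that
\[
a\sup_{|\xi|=1}\|S_\xi\|<1 .
\]
The \emph{tube} $\Omega$ is the set of normal vectors of length less than $a$, with the metric pulled back by $(x,\xi)\mapsto X(x)+\xi$. Now $\kappa^2$ denotes the first Dirichlet eigenvalue of the ball of radius $a$ in $\R^k$, and $\chi$ the positive, $L^2$-normalized, radial eigenfunction. The objects $\cH$, $\cQ$, $\cD(U)$ and $\cN$ are defined as before. Such tubes were considered by Lin and Lu \cite{LL06}, whose criterion for a bound state requires $\int_\Sigma K\le0$ in the case of surfaces.

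\begin{thm}\label{t:tubes}
Theorem~\ref{t:main} holds for the tube about a surface in $\R^n$, with $-2\pi m$ in place of $-4\pi m$. In particular, $\inf\sigma(-\Delta_\Omega)<\kappa^2$ unless $\Sigma$ is a plane.
\end{thm}

\begin{proof}
The proofs of Theorems~\ref{t:comparison} and~\ref{t:main} use the geometry of $\Omega$ only through Lemma~\ref{l:forms}, and Lemmas~\ref{l:pog} and~\ref{l:quant} hold in $\R^n$. So it suffices to verify Lemma~\ref{l:forms} with $v_Z=\langle Z,\xi\rangle\chi$ for $Z\in\Lip_c(\Sigma)^n$.

The horizontal spaces of the normal connection are orthogonal to the fibers of $\Omega$ and carry the metric $(1+S_\xi)^2$. The volume element is $J\dd\xi\dA$, where
\[
J=\det(1+S_\xi)=1-\langle\bH,\xi\rangle+\det S_\xi .
\]
The last term is a quadratic form in $\xi$, and the Gauss equation reads $\Delta_\xi J=2K$. The radial function $\chi$ has no horizontal gradient. Hence, two integrations by parts in the fibers give
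\[
\cQ(\chi,f\chi)=-\iint f\chi\,\langle\nabla_\xi\chi,\nabla_\xi J\rangle\dd\xi\dA=\frac12\iint\chi^2\big(\langle\nabla_\xi f,\nabla_\xi J\rangle+2Kf\big)\dd\xi\dA
\]
for $f=\varphi$ and for $f=\langle Z,\xi\rangle$. The terms which are odd in $\xi$ integrate to zero, and (b) follows. The horizontal derivative of $\langle Z,\xi\rangle$ over a tangent vector $w$ is $\langle\partial_wZ,\xi\rangle+\langle Z,S_\xi w\rangle$, which gives (c).

For (a), we have to show that $B=\int\chi^2J\,(1+S_\xi)^{-2}\dd\xi\le5/2$ at every point of $\Sigma$. By scaling, let $a=1$. Averaging over $\pm\xi$ as in the proof of Lemma~\ref{l:forms}, we obtain
\[
B\le\int\chi^2\Big(\frac2{1-\|S_\xi\|^2}-1\Big)\dd\xi\le2\int\frac{\chi^2}{1-|\Pi\xi|^2}\dd\xi-1 .
\]
Here $\Pi$ is the orthogonal projection onto the orthogonal complement of the kernel of $\xi\mapsto S_\xi$. Its rank $q$ is at most $3$, the dimension of the space of symmetric $2\times2$ matrices.

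Let $z_1<z_2<\ldots$ be the positive zeros of the Bessel function of order $k/2-1$. By the product formula for Bessel functions, $\chi$ is a multiple of $\prod_{i\ge1}(1-z_1^2|\xi|^2/z_i^2)$. Hence $\chi/(1-|\xi|^2)$ is decreasing in $|\xi|$. On the other hand, the spherical means of $(1-|\Pi\xi|^2)^{-1}$ are nondecreasing. By Chebyshev's integral inequality, the last integral can therefore only grow if $\chi^2$ is replaced by the probability density proportional to $(1-|\xi|^2)^2$. The image of this density under $\Pi$ is proportional to $(1-|y|^2)^p$ on the unit ball of $\R^q$, where $p=2+(k-q)/2\ge2$. Thus,
\[
\int\frac{\chi^2}{1-|\Pi\xi|^2}\dd\xi\le\frac{\int(1-|y|^2)^{p-1}\dd y}{\int(1-|y|^2)^{p}\dd y}=1+\frac q{2p}\le\frac74 ,
\]
and $B\le5/2$.
\end{proof}

\appendix
\section{Smoothing of surfaces with mean curvature in $W^{-1,2}$}
We first show that a perturbation with square integrable gradient does not affect the total curvature. Quantities with a bar belong to the immersion $\bar X$, while $\nabla$ and $\Delta$ always refer to $g$.

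\begin{lemma}\label{l:pert}
Let $X$ be a surface in $\R^n$. Let $Y\in C^2(\Sigma)^n$ be such that $|\nabla Y|\le1/2$, $\nabla Y\in L^2$ and $\nabla^2Y$ is bounded. Then $\bar X=X+Y$ is a surface whose metric is comparable to $g$, and
\begin{equation}\label{e:pert}
\Big|\int_\Sigma K\psi^2\dA-\int_\Sigma\bar K\psi^2\dd\bar A\Big|\le C\|\nabla\psi\|_2
\end{equation}
for all $\psi\in\Lip_c(\Sigma)$ with $0\le\psi\le1$.
\end{lemma}

\begin{proof}
For $s\in[0,1]$, the map $X+sY$ is an immersion whose metric lies between $g/4$ and $9g/4$. Its Hessian $\II+s\nabla^2Y$ is bounded, and hence so is its second fundamental form. Let $G(\cdot,s)$ be its Gauss map, with values in the Grassmannian of oriented $2$-planes in $\R^n$. Then $G$ is of class $C^1$, and
\[
|\nabla G|\le C,\qquad|\partial_sG|\le C|\nabla Y| .
\]
Let $\beta$ be the curvature form of the tautological plane bundle over the Grassmannian; for $n=3$ this is the area form of $\mathbb S^2$. It is a smooth closed $2$-form, and $G(\cdot,0)^*\beta=K\dA$ and $G(\cdot,1)^*\beta=\bar K\dd\bar A$. The continuous form $G^*\beta$ is closed in the sense of distributions. By Stokes' theorem, the left hand side of \eqref{e:pert} equals
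\[
\Big|\int_{\Sigma\times[0,1]}\mathrm{d}(\psi^2)\wedge G^*\beta\Big|\le C\int_0^1\!\!\int_\Sigma|\nabla\psi||\nabla G||\partial_sG|\dA\dd s\le C\|\nabla Y\|_2\|\nabla\psi\|_2 .\qedhere
\]
\end{proof}

\begin{lemma}\label{l:smooth}
Let $X$ be a surface in $\R^n$ with $\bH\in W^{-1,2}$. Then there is a smooth immersion $\bar X:\Sigma\to\R^n$ whose metric is comparable to $g$, such that $\bar\bH\in L^2$ and \eqref{e:pert} holds.
\end{lemma}

\begin{proof}
\emph{Step 1: We may assume that $X$ is smooth.} If the function $\varepsilon$ in \eqref{e:whitney} is small enough, then Lemma~\ref{l:pert} applies to $Y=X_1-X$, and $\bH_1\dA_1-\bH\dA$ has a square integrable density with respect to $\mathrm{d}A$. The Sobolev norms of $g$ and $g_1$ are equivalent, so $\bH_1\in W^{-1,2}$. Hence it suffices to prove the lemma for $X_1$.

\emph{Step 2: Definition of $\bar X$.} Let $P_s=\mathrm{e}^{s\Delta}$ be the heat semigroup of $g$, acting componentwise. As $g$ is complete and $K$ is bounded from below, the Bakry--\'Emery gradient estimate \cite[Section~4.7]{BGL} gives
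\[
\|\nabla P_sf\|_\infty\le Cs^{-1/2}\|f\|_\infty,\qquad0<s\le1 .
\]
Since $\bH$ is bounded, we can define
\[
Y=\int_0^\sigma P_s\bH\dd s\qquad\mbox{and}\qquad\bar X=X+Y .
\]
Then $|\nabla Y|\le C\sqrt\sigma$, and we fix $\sigma\in(0,1]$ such that $|\nabla Y|\le1/2$. In the sense of distributions,
\begin{equation}\label{e:lap}
\Delta Y=P_\sigma\bH-\bH\qquad\mbox{and}\qquad\Delta\bar X=P_\sigma\bH .
\end{equation}
In particular, $\bar X$ is smooth.

\emph{Step 3: The Hessians of $\bar X$ and $Y$ are bounded.} Geodesics of $\Sigma$ have uniformly bounded curvature in $\R^n$, so the lengths of geodesic loops are bounded away from zero. As $K$ is bounded, $g$ has positive injectivity radius. By \cite{JK}, there are harmonic coordinates on all balls of some fixed radius, in which $g$ is uniformly elliptic and uniformly bounded in $C^{1,1/2}$. In these coordinates, \eqref{e:lap} reads $g^{ij}\partial_i\partial_j\bar X=P_\sigma\bH$. The right hand side is bounded and Lipschitz, and $\nabla\bar X$ is bounded. Interior Schauder estimates, applied to $\bar X$ minus its value at the center of the ball, give $|\nabla^2\bar X|\le C$. Since $\nabla^2X=\II$, also $\nabla^2Y$ is bounded.

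\emph{Step 4: $P_\sigma\bH$ and $\nabla Y$ are square integrable.} As $\bH$ is bounded and $g$ is complete, \eqref{e:dual} extends by approximation to all $Z\in W^{1,2}\cap L^1$. For $Z\in C_c^\infty(\Sigma)^n$ and $0<s\le1$, the field $P_sZ$ belongs to this space. The symmetry of the heat kernel and the spectral theorem yield
\[
\Big|\int_\Sigma\langle P_s\bH,Z\rangle\Big|=\Big|\int_\Sigma\langle\bH,P_sZ\rangle\Big|\le C\|P_sZ\|_{1,2}\le Cs^{-1/2}\|Z\|_2 .
\]
So $\|P_s\bH\|_2\le Cs^{-1/2}$. It follows that $P_\sigma\bH\in L^2$ and $Y\in L^2$, and by \eqref{e:lap} the field $\Delta Y$ satisfies an estimate of the form \eqref{e:dual}. For $\theta\in\Lip_c(\Sigma)$ with $0\le\theta\le1$ and $|\nabla\theta|\le1$, we infer
\[
\|\nabla(\theta Y)\|_2^2=-\int_\Sigma\langle\Delta Y,\theta^2Y\rangle+\int_\Sigma|Y|^2|\nabla\theta|^2\le C\big(\|\nabla(\theta Y)\|_2+\|Y\|_2\big)+\|Y\|_2^2 .
\]
Hence $\|\nabla(\theta Y)\|_2$ is bounded independently of $\theta$. By completeness, $\theta$ can be taken equal to $1$ on any compact set, so $\nabla Y\in L^2$.

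\emph{Step 5: Conclusion.} By Steps 2--4, Lemma~\ref{l:pert} applies and gives \eqref{e:pert}. The second fundamental form of $\bar X$ is the component of $\nabla^2\bar X$ normal to $\bar X$, because the terms containing Christoffel symbols are tangential. Therefore,
\[
\bar\bH=\big(\bar g^{ij}\nabla^2_{ij}\bar X\big)^\perp=\big(\Delta\bar X+(\bar g^{ij}-g^{ij})\nabla^2_{ij}\bar X\big)^\perp .
\]
Since $|\bar g^{-1}-g^{-1}|\le C|\nabla Y|$, we obtain $|\bar\bH|\le|P_\sigma\bH|+C|\nabla Y|\in L^2$.
\end{proof}

\begin{thebibliography}{DOBR15}

\bibitem[BGL14]{BGL} D. Bakry, I. Gentil, and M. Ledoux. {\em Analysis and Geometry of Markov Diffusion Operators}. Springer, Cham, 2014.

\bibitem[BC14]{BC} P. B\'erard and P. Castillon. Inverse spectral positivity for surfaces. {\em Rev. Mat. Iberoam.}, 30: 1237--1264, 2014.

\bibitem[CEK04]{CEK} G. Carron, P. Exner, and D. Krej\v{c}i\v{r}\'ik. Topologically nontrivial quantum layers. {\em J. Math. Phys.}, 45: 774--784, 2004.

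\bibitem[Cas06]{Cas} P. Castillon. An inverse spectral problem on surfaces. {\em Comment. Math. Helv.}, 81: 271--286, 2006.

\bibitem[CM02]{CM} T. H. Colding and W. P. Minicozzi II. Estimates for parametric elliptic integrands. {\em Int. Math. Res. Not.}, 2002(6): 291--297, 2002.

\bibitem[DKP24]{DKP} U. Das, M. Keller, and Y. Pinchover. On Landis' conjecture for positive Schr\"odinger operators on graphs. {\em arXiv} preprint, 2024; to appear in {\em Int. Math. Res. Not.}

\bibitem[DOBR15]{DOR} M. Dauge, T. Ourmi\`eres-Bonafos, and N. Raymond. Spectral asymptotics of the Dirichlet Laplacian in a conical layer. {\em Commun. Pure Appl. Anal.}, 14: 1239--1258, 2015.

\bibitem[DE95]{DE} P. Duclos and P. Exner. Curvature-induced bound states in quantum waveguides in two and three dimensions. {\em Rev. Math. Phys.}, 7: 73--102, 1995.

\bibitem[DEK01]{DEK} P. Duclos, P. Exner, and D. Krej\v{c}i\v{r}\'ik. Bound states in curved quantum layers. {\em Comm. Math. Phys.}, 223: 13--28, 2001.

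\bibitem[EK15]{EK} P. Exner and H. Kova\v{r}\'ik. {\em Quantum Waveguides}. Springer, Cham, 2015.

\bibitem[EL20]{EL} P. Exner and V. Lotoreichik. Spectral asymptotics of the Dirichlet Laplacian on a generalized parabolic layer. {\em Integral Equations Operator Theory}, 92, 2020.

\bibitem[E\v{S}89]{ES} P. Exner and P. \v{S}eba. Bound states in curved quantum waveguides. {\em J. Math. Phys.}, 30: 2574--2580, 1989.

\bibitem[ET10]{ET} P. Exner and M. Tater. Spectrum of Dirichlet Laplacian in a conical layer. {\em J. Phys. A}, 43: 474023, 2010.

\bibitem[GJ92]{GJ} J. Goldstone and R. L. Jaffe. Bound states in twisting tubes. {\em Phys. Rev. B}, 45: 14100--14107, 1992.

\bibitem[Hir76]{Hir} M. W. Hirsch. {\em Differential Topology}. Springer, New York, 1976.

\bibitem[Hub57]{Hub} A. Huber. On subharmonic functions and differential geometry in the large. {\em Comment. Math. Helv.}, 32: 13--72, 1957.

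\bibitem[JK82]{JK} J. Jost and H. Karcher. Geometrische Methoden zur Gewinnung von a-priori-Schranken f\"ur harmonische Abbildungen. {\em Manuscripta Math.}, 40: 27--77, 1982.

\bibitem[LL06]{LL06} C. Lin and Z. Lu. On the discrete spectrum of generalized quantum tubes. {\em Comm. Partial Differential Equations}, 31: 1529--1546, 2006.

\bibitem[LL07a]{LL07} C. Lin and Z. Lu. Existence of bound states for layers built over hypersurfaces in $\R^{n+1}$. {\em J. Funct. Anal.}, 244: 1--25, 2007.

\bibitem[LL07b]{LL07b} C. Lin and Z. Lu. Quantum layers over surfaces ruled outside a compact set. {\em J. Math. Phys.}, 48: 053522, 2007.

\bibitem[LR12]{LR} Z. Lu and J. Rowlett. On the discrete spectrum of quantum layers. {\em J. Math. Phys.}, 53: 073519, 2012.

\bibitem[M\v{S}95]{MS} S. M\"uller and V. \v{S}ver\'ak. On surfaces of finite total curvature. {\em J. Differential Geom.}, 42: 229--258, 1995.

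\bibitem[OBP18]{OP} T. Ourmi\`eres-Bonafos and K. Pankrashkin. Discrete spectrum of interactions concentrated near conical surfaces. {\em Appl. Anal.}, 97: 1628--1649, 2018.

\bibitem[Pin07]{P} Y. Pinchover. A Liouville-type theorem for Schr\"odinger operators. {\em Comm. Math. Phys.}, 272: 75--84, 2007.

\bibitem[Pog81]{Pog} A. V. Pogorelov. On the stability of minimal surfaces. {\em Soviet Math. Dokl.}, 24: 274--276, 1981.

\bibitem[ST89]{ST} K. Shiohama and M. Tanaka. An isoperimetric problem for infinitely connected complete open surfaces. In: {\em Geometry of Manifolds}, 317--343. Academic Press, Boston, 1989.

\bibitem[Whi87]{W} B. White. Complete surfaces of finite total curvature. {\em J. Differential Geom.}, 26: 315--326, 1987. Correction: 28: 359--360, 1988.

\end{thebibliography}

\end{document}
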